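# Conformal loop ensembles and the Gaussian free field as scaling limits of dense $O(n)$ models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the loops of the $O(n)$ model on the hexagonal lattice converge to $\mathrm{CLE}_\kappa$, with $n=-2\cos(4\pi/\kappa)$, at Nienhuis' dense edge weight and for all $n$ in an interval $[1,n_0]$. The branches of Sheffield's exploration tree converge to radial $\mathrm{SLE}_\kappa(\kappa-6)$, and the winding of the tree converges to an explicit multiple of the Gaussian free field. For these parameters this answers both parts of the first open problem in Sheffield's paper. The free field limit appears to be new even for critical percolation. The proof treats the spin of the parafermionic observable as a small parameter. It does not use the FKG inequality for $n>1$, and obtains crossing estimates and conformal invariance together.

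## 1 Introduction

### 1.1 Overview

The $O(n)$ model gives a collection of disjoint loops on the hexagonal lattice a weight $n$ per loop and $x$ per edge. For $0<n\le2$ and $x>(2+\sqrt{2-n})^{-1/2}$ it is predicted to be in a dense phase, described by $\mathrm{SLE}_\kappa$ with $n=-2\cos(4\pi/\kappa)$ and $4\le\kappa<8$ [N, KN].

Sheffield [S] constructed $\mathrm{CLE}_\kappa$ as the candidate limit of all the loops. He also encoded each loop configuration by an exploration tree, and defined a height function from the winding of its branches. His Problem 8.1 asks whether the loops converge to $\mathrm{CLE}_\kappa$, and conjectures that for $\kappa>4$ the height function converges to a multiple of the Gaussian free field.

We prove both statements on an interval of Nienhuis' dense curve
$$n=2\cos\frac{(1-4\sigma)\pi}{3},\qquad \frac1x=2\cos\frac{(1-\sigma)\pi}{3},\qquad \kappa=\frac{6}{1+2\sigma},\qquad 0\le\sigma\le\tfrac14. \tag{1.1}$$
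Equivalently, $x=(2-\sqrt{2-n})^{-1/2}$ and $n=-2\cos(4\pi/\kappa)$. The point $\sigma=0$ is critical site percolation.

Let $\Omega_k$ be connected lattice domains without holes (Section 2.1). Let $\varphi_k:\mathbb D\to\Omega_k$ be conformal maps such that $|\varphi_k'(0)|\to\infty$ and $a_k=\varphi_k(1)$ is a boundary mid-edge. No regularity of the boundaries is assumed.

**Theorem 1.1.** *There is $n_0>1$ such that the following hold for $1\le n\le n_0$, with $x$ and $\kappa$ given by (1.1).*

1. ***Tree.*** *The radial Loewner driving function of the branch from $a_k$ to the face at $\varphi_k(0)$ converges in law, locally uniformly, to that of radial $\mathrm{SLE}_\kappa(\kappa-6)$.*
2. ***Loops.*** *Fix distinct $\zeta_1,\dots,\zeta_m\in\mathbb D$ and puncture $\Omega_k$ at the face centres nearest to the $\varphi_k(\zeta_i)$. The multiset of free homotopy classes of the loops surrounding at least two punctures converges in law to the corresponding multiset for nested $\mathrm{CLE}_\kappa$ in $\mathbb D\setminus\{\zeta_1,\dots,\zeta_m\}$.*
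3. ***Height function.*** *Let $h_k(z)$ be the number of left turns minus right turns of the branch from $a_k$ to the face $z$. Let $w_k(z)$ be the total turning of the hyperbolic geodesic from $a_k$ to $z$. Tested against continuous functions of compact support,*
$$\Big(\frac\pi3h_k-w_k\Big)\circ\varphi_k\ \longrightarrow\ -\frac{\pi(6-\kappa)}{\kappa-4}+\frac{2\sqrt\kappa}{\kappa-4}\,\Gamma$$
*in law and in all moments. Here $\Gamma$ is the Gaussian free field with covariance $G(\zeta,\zeta')=\log\big|(1-\zeta\overline{\zeta'})/(\zeta-\zeta')\big|$.*

The main step concerns a single interface.

**Theorem 1.2.** *For the same parameters, suppose $b_k=\varphi_k(-1)$ is a boundary mid-edge. Let $\gamma_k$ be the path in the model with one chordal path from $a_k$ to $b_k$. Then $\varphi_k^{-1}(\gamma_k)$ converges in law to chordal $\mathrm{SLE}_\kappa$, in the uniform metric modulo reparameterization.*

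We give no explicit value of $n_0$, and we treat only the edge weight (1.1). The convergence in part 2 is the notion used for double dimers in [BC]. It is weaker than uniform convergence of the loops, which we do not prove.

### 1.2 Related work

On the hexagonal lattice, convergence to SLE and CLE is known for percolation [Sm1, CN] and for the critical Ising model [CDHKS, BH]. Both have $n=1$. At $n=2$, a free field limit for the Lipschitz height function, which is different from $h_k$, is given in [O2]. For the square-lattice random-cluster model with $1\le q\le4$, convergence to CLE has recently been announced in [O1, ADHLM]. We use none of these results, and we know of no published scaling limit for the hexagonal $O(n)$ model with non-integer $n$. For the uniform spanning tree, convergence of the winding to the free field is due to Kenyon [K]. Section 8 follows the strategy of Berestycki, Laslier and Ray [BLR].

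The FKG inequality of [DGPS] requires $nx^2\le1$, while $nx^2>1$ on (1.1) for $1<n<2$. In this range Glazman, Harel and Zelesko [GHZ], extending [CGHP], showed that translation-invariant Gibbs measures have infinitely many loops around each face. They did not obtain crossing estimates there.

Several of our tools come from earlier work:

- The observable is Smirnov's [Sm2, DS].
- The marking in Section 3 is a version of the defect representations of [CGHP, GHZ].
- Lemma 3.2 follows a recursion of Gouéré [G], and Lemma 3.3 is in the spirit of disagreement percolation [vdB].
- Lemma 2.2 and the passage from observables to curves come from Kemppainen and Smirnov [KS].

### 1.3 Outline

The observable has vanishing discrete contour integrals. The well-known obstacle is to show that its values at nearby edges are close. When $\sigma$ is small, the observable is the expectation of a phase that turns only slightly at each scale. Mixing from scale to scale then dominates the oscillation.

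Section 2 fixes notation. Section 3 assumes one crossing estimate, for domains up to a given size, and deduces mixing estimates. Section 4 uses them to prove continuity of the observable. Section 5 identifies its limit and proves convergence of the interface.

These steps remain valid as $\sigma\to0$, where the limit is $\mathrm{SLE}_6$. Section 6 uses this to improve the assumed estimate, which must therefore hold for all sizes. Sections 7 and 8 prove Theorem 1.1, and Section 9 lists open problems.

## 2 Discrete setting

### 2.1 Domains and configurations

We use the triangular lattice of side one. Its vertices, called **sites**, are the faces of the hexagonal lattice. Its **triangles** are the vertices of the hexagonal lattice. A **mid-edge** is the midpoint of a side, and a **half-edge** joins the centre of a triangle to one of its mid-edges.

A **domain** is a finite set $\Omega$ of triangles such that the union of all other closed triangles is connected. We also write $\Omega$ for the complement of that union, an open set with simply connected components. Sites in this open set are **interior**.

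A **configuration** $\omega$ is a set of half-edges of $\Omega$ forming disjoint simple loops and possibly one further simple path $\gamma$. The path runs from a mid-edge $a\in\partial\Omega$ to a mid-edge $z$ in $\Omega$ or on $\partial\Omega$. We call $a$ and $z$ the **sources**. The weight of $\omega$ is $n^{\#\text{loops}}x^{\#\text{triangles visited}}$, and the partition function with sources is $Z_\Omega(a,z)$.

Fix a **reference configuration** $\rho$ with the given sources. Every configuration is uniquely $\rho+\partial S$ modulo 2, where $S$ is a set of interior sites and $\partial S$ is the boundary of their hexagons. Without sources and with $\rho=\emptyset$, we call the sites of $S$ black and all others white. With two boundary sources we colour one boundary arc black and the other white, and $\omega$ again separates the colours.

We often **reveal** triangles one at a time, each touching the complement of $\Omega$ or an earlier triangle. Suppose the revealed part consists of vacant triangles, whole loops, and either an initial segment of $\gamma$ or, if there are no sources, at most one arc of a loop. Then what remains is the model in a smaller domain.

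This remaining model has a reference configuration that differs from $\rho$ only next to revealed triangles. To obtain it, write $\omega=\rho+\partial S$ and keep only the sites of $S$ that are corners of revealed triangles.

### 2.2 The observable

Let $W(\gamma)$ be the total turning of $\gamma$, and put
$$F(z)=\sum_{\omega\text{ with sources }a,z}e^{-i\sigma W(\gamma)}\,\mathrm{weight}(\omega).$$

**Lemma 2.1** ([Sm2, DS]). *If $p,q,r\ne a$ are the mid-edges of a triangle of $\Omega$ with centre $v$, then $(p-v)F(p)+(q-v)F(q)+(r-v)F(r)=0$.*

*Proof.* Consider a path that stops when it first reaches the triangle. If $v$ is vacant, group it with its two one-step extensions. The group contributes a multiple of $1+2x\cos((2+\sigma)\pi/3)$.

If $v$ lies on a loop, group it with the two paths that continue around that loop. These turn by a further $\pm4\pi/3$, since $a\in\partial\Omega$. The group contributes a multiple of $n+2\cos((2+4\sigma)\pi/3)$. Both expressions vanish by (1.1). ∎

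### 2.3 Annuli and tubes

Two triangles are **neighbours** in $\Omega$ if they share a point of the open set $\Omega$. A **chain** is a sequence of successive neighbours. As a lattice set, $B(p,r)$ consists of the triangles meeting that disc. We do not track bounded additive changes of radii.

An annulus $A(p,r,Kr)$, with $r\ge1$, has **ratio** $K$. It is a **boundary annulus** if $B(p,r)$ meets the complement of $\Omega$. Two sets are **$K$-separated** if some boundary annulus of ratio $K$ is crossed by every chain between them.

We use Koebe's theorems and Beurling's estimate freely. In particular, let $g:\Omega\to\mathbb D$ be conformal, with $g(z)=0$ and $d=\operatorname{dist}(z,\partial\Omega)$. Then every connected $E\subset\Omega$ satisfies
$$\operatorname{diam}g(E)\le C(\operatorname{diam}E/d)^{1/2}. \tag{2.1}$$
So all triangles have small images when $d$ is large.

A **tube of length $t$** is the preimage of $(0,t)\times(0,\pi)$ under a conformal map from a component of $\Omega$ to the strip $\mathbb R\times(0,\pi)$. It has two **sides** on $\partial\Omega$, and a curve **crosses** it by joining its two ends. Its **width** $\ell$ is the infimum of the diameters of the crosscuts joining its sides within it.

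**Lemma 2.2.** *There is $p\in\partial\Omega$ such that every curve crossing the tube meets $B(p,2\ell)$ and has diameter at least $(\sqrt t/\pi-1)\ell$. If $t\ge1$, then $\ell\le Cd$, where $d$ is the distance from the centre of the tube to $\partial\Omega$.*

*Proof.* Take for $p$ an end of a crosscut of diameter at most $2\ell$. If a crossing has diameter $D$, every crosscut has length at least $\ell$ inside its $\ell$-neighbourhood. The crosscuts have extremal length $\pi/t$, so $\pi/t\ge\ell^2/(\pi(D+\ell)^2)$.

Brownian motion from the centre leaves the tube through each side with probability bounded below. By Beurling's estimate it can do so within distance $Cd$, which gives the last claim. ∎

No path of hexagonal edges crosses a tube of width below $1/10$, so we may ignore such tubes. The two ends of any other long tube are $c\sqrt t$-separated.

## 3 Mixing from a crossing hypothesis

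Let $L$ be a large absolute constant, to be fixed in Section 6. Call $(\sigma,V)$ **good** if the following holds. In every domain with at most $V$ triangles and no sources, each boundary annulus of ratio $L$ is crossed by a loop with probability at most $1/8$.

*In Sections 3–5 we assume that $(\sigma,V)$ is good, that $0<\sigma\le\sigma_0(L)$, and that all domains have at most $V$ triangles.* Constants and $o(1)$ terms may depend on $L$, but not on $\sigma$ or $V$.

**Lemma 3.1.** *For $r\ge1$, the expected number of loops of diameter at least $r$ meeting $B(p,Kr)$ is at most $C(K)$.*

*Proof.* By conditioning on $\gamma$ we may assume there are no sources. Given any annulus of ratio $L$, reveal the triangles outside it in order of decreasing distance, each with its loop. Once a crossing loop is found, the annulus is a boundary annulus of the remaining domain. Each further crossing loop therefore exists with conditional probability at most $1/8$, and their expected number is at most $8/7$.

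Now cover $B(p,Kr)$ by discs of radius $r/(4L)$. If $r<4L$, count triangles instead. ∎

### 3.1 Marks and swaps

Independently **mark** each loop with probability $(n-1)/n$ and each vacant triangle with probability $1-x$. Both probabilities are $O(\sigma)$. The triangles on a marked loop are called marked, and $\gamma$ is never marked. A marked configuration has weight
$$x^{|\Omega|}\,(n-1)^{\#\text{marked loops}}\Big(\frac{1-x}{x}\Big)^{\#\text{marked vacant triangles}}. \tag{3.1}$$
This does not depend on the unmarked part, which may be any $\rho+\partial S$ avoiding the marked triangles.

Take independent marked samples in two domains, with any sources. Let $\mathcal M$ be the union of their closed marked triangles.

**Lemma 3.2.** *For $r\ge1$, the probability that $\mathcal M$ crosses $A(p,r,2r)$ is at most $C\sigma$.*

*Proof.* Condition on the paths. Let $q(r)$ be the supremum of this probability over $p$ and over pairs of domains without sources. Then $q(r)\le C\sigma$ for $r\le1000$.

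Let $r\ge10$. A crossing of $A(p,100r,200r)$ contains crossings of $A(p_1,r,2r)$ and $A(p_2,r,2r)$, where $p_1,p_2$ belong to fixed nets of bounded size on the circles of radii $120r$ and $180r$.

In both samples reveal, with their marks, the triangles outside $B(p_2,10r)$ and the loops through them. This decides the first crossing. The second uses only unrevealed triangles, unless a marked loop of diameter at least $r$ meets $B(p,300r)$. By Lemma 3.1,
$$q(100r)\le Cq(r)^2+C\sigma.$$
The claim follows by induction for small $\sigma$. ∎

Now fix reference configurations $\rho_1,\rho_2$ in the domains $\Omega_1,\Omega_2$. Let $\Delta$ contain every triangle at which the domains or the reference configurations differ. Let $N\subset\Omega_1\cap\Omega_2$ be disjoint from $\Delta$. Let $\mathcal B$ be the event that some chain in $\Omega_1\cup\Omega_2$ from $N$ to $\Delta$ has all its intermediate triangles in $\mathcal M$.

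**Lemma 3.3.** *(a) There is a measure-preserving involution of $\mathcal B^c$ that exchanges the two configurations on $N$ and leaves both unchanged on $\Delta$. In particular, their laws on $N$ are within $\mathbb P(\mathcal B)$ in total variation.*

*(b) Let $\rho_*$ be a path in $N$ such that each $\rho_i+\rho_*$ is a configuration. Let $Z_i$ and $Z_i^*$ be the partition functions with the sources of $\rho_i$ and of $\rho_i+\rho_*$. Then*
$$Z_1Z_2^*\,\mathbb P'(\mathcal B^c)=Z_1^*Z_2\,\mathbb P''(\mathcal B^c),$$
*where $\mathbb P'$ and $\mathbb P''$ are the corresponding product measures.*

*Proof.* Let $\mathcal C$ consist of $N$ and all triangles of $\mathcal M$ joined to $N$ by a chain in $\mathcal M$. Off $\mathcal B$, no triangle of $\mathcal C$ belongs to or neighbours $\Delta$. So each corner of a triangle of $\mathcal C$ is interior to both domains or to neither.

Write the unmarked parts as $\rho_i+\partial S_i$. Exchange the marks and marked loops in $\mathcal C$, and exchange the restrictions of $S_1,S_2$ to the interior corners of $\mathcal C$.

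Each marked loop lies in $\mathcal C$ or misses it. In a triangle of $\mathcal C$ the unmarked parts are exchanged, because $\rho_1=\rho_2$ there. A triangle of $\Delta$, or a marked triangle outside $\mathcal C$, has no exchanged corner and is unchanged. Thus the unmarked parts still avoid the marks. The set $\mathcal C$ and the product of the weights (3.1) are preserved, which proves (a).

The same map proves (b), since $\rho_*$ vanishes outside $\mathcal C$. ∎

### 3.2 Unforced crossings

**Lemma 3.4.** *(a) Let $A$ be a boundary annulus of ratio $100L$. With probability at least $3/4$, no arc of $\omega$ crosses $A$ within a component of $\Omega\cap A$ that misses $\rho$.*

*(b) There is $K_0$ such that, if $\rho$ and $E$ are $K_0$-separated, then $\gamma$ visits $E$ with probability at most $1/2$.*

*Proof.* (a) Compare $(\Omega,\rho)$ with $(\Omega,\emptyset)$. Let $N$ be the part of these components lying in the middle subannulus of ratio $L$. A chain from $N$ to $\rho$ must leave $A$. By Lemmas 3.2 and 3.3, the crossing probability is at most $1/8+C\sigma$.

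(b) In the separating annulus choose two disjoint subannuli of ratio $100L$. Suppose $\gamma$ reaches $E$. Consider its last previous visit to a component, of either subannulus, that meets $\rho$. A chain from $\rho$ within that component, followed by the rest of $\gamma$, crosses the whole annulus. So the rest of $\gamma$ crosses the other subannulus in a component missing $\rho$. The same conclusion holds if there is no such visit. Apply (a) twice. ∎

**Lemma 3.5.** *(a) If $\rho$ lies entirely inside or entirely outside a boundary annulus of ratio $K$, then $\gamma$ crosses it with probability at most $CK^{-c}$. If $\rho$ lies beyond one end of a tube of length $t$, then $\gamma$ crosses it with probability at most $Ce^{-ct}$.*

*(b) Without sources, the same bounds hold for the expected number of loops crossing a boundary annulus or a tube.*

*Proof.* Cut the annulus or tube into pieces of large fixed modulus. This gives sets $E_0\subset E_1\subset\cdots$, with $E_j$ being $10K_0$-separated from $\Omega\setminus E_{j+1}$. For tubes we use Lemma 2.2.

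When $\gamma$ first leaves $E_j$, the remaining model has a reference configuration within two steps of $E_j$. By Lemma 3.4(b), $\gamma$ then leaves $E_{j+1}$ with probability at most $1/2$. This proves (a).

For (b), reveal the loops meeting $E_0$ one at a time. By Lemma 3.1 the expected number that leave $E_1$ is bounded. Apply (a) to each of them at the moment it leaves $E_1$. ∎

**Lemma 3.6.** *Suppose that, for each of the two samples, $B(p,r)$ meets the complement of the domain or contains a source. Then $\mathcal M$ crosses $A(p,r,Kr)$ with probability $\sigma\,o(1)$ as $K\to\infty$.*

*Proof.* After conditioning on the paths, the annulus is a boundary annulus for both samples. Let $q(K)$ be the supremum of the crossing probability in this situation. Reveal everything outside $B(p,K^2r)$, as in Lemma 3.2. Lemma 3.5(b) gives $q(K^4)\le q(K)^2+C\sigma K^{-c}$. Since $q\le C\sigma\le1/2$, the claim follows. ∎

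## 4 Regularity of the observable

### 4.1 Winding from one scale to the next

A **state** $s=(\Omega,a)$ is a connected domain with a boundary mid-edge. Fix a target $z$ and put $d(s)=\max(1,\operatorname{dist}(z,\partial\Omega))$. Let $g_s:\Omega\to\mathbb D$ be the conformal map sending $z$ to $0$ and $a$ to $1$.

Let $w_s(z)$ be the total turning of the hyperbolic geodesic from $a$ to $z$, and put $Y_s=W(\gamma)-w_s(z)$. Then $Y_s$ is the total increment of $\arg g_s$ along $\gamma$. Indeed, the two quantities agree modulo $2\pi$, vary continuously under isotopy, and vanish for the geodesic. If $z\in\partial\Omega$, then $W$ is deterministic and we put $Y_s=0$.

If revealing turns $s$ into $s'$, then $X(s,s')=Y_s-Y_{s'}$ is determined by the revealed part. With $\Phi(s)=\Phi(s,z)=\mathbb E[e^{-i\sigma Y_s}]$ we have
$$F(z)=Z_\Omega(a,z)\,e^{-i\sigma w_s(z)}\,\Phi(s),\qquad \Phi(s)=\mathbb E\big[e^{-i\sigma X(s,s')}\Phi(s')\big]. \tag{4.1}$$

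Let $d=d(s)$ be large. Let $N\subset\Omega$ be a domain containing $B(z,d/100)$ but not the triangle at $a$. Reveal all triangles outside $N$, the loops through them, and $\gamma$ up to its last visit outside $N$. Every completion of this data lies in $N$ and yields the same data, so (4.1) applies. Call the resulting state $s_N$. It is determined by the restriction of $\omega$ to $N$.

**Lemma 4.1.** *For $1\le r\le d$ and $X=X(s,s_N)$,*
$$\mathbb P(d(s_N)\le r)\le C(r/d)^c,\qquad \mathbb E\big[X^4;\,d(s_N)\ge r\big]\le C(1+\log(d/r))^4.$$

*Proof.* If $d(s_N)\le r$, then either a loop crosses $A(z,r,d/100)$, or $\gamma$ crosses it outwards after reaching $B(z,r)$. For the first event, condition on $\gamma$ and use Lemma 3.5(b). For the second, stop $\gamma$ just before $B(z,r)$ and use Lemma 3.5(a).

We turn to the second bound. For any state, the derivative of $\arg g_s$ along a radius of $B(z,d(s))$, at distance $t$ from the circle, is $O((t\,d(s))^{-1/2})$, by Koebe and Beurling. So $\arg g_s$ varies by $O(1)$ along radii. One such radius $\Lambda$ ends on $\partial\Omega$. Hence $\arg g_s$ varies by $O(1)$ along any curve avoiding $\Lambda$. This has two consequences.

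- We have $|Y_s|\le Cd(s)$, since $\gamma$ crosses $\Lambda$ at most $Cd(s)$ times.
- Up to $O(1)$, $X(s,s')$ is the increment of $\arg g_s$ along the revealed segment of $\gamma$, continued in any way in the new domain until it first hits the inscribed disc $B(z,d(s'))$.

Fix a large $d_0$. Let $s_j$ be the state after $j$ steps of $\gamma$, with no loops revealed. By these two facts, $X(s,s_N)=X(s,s_j)+O(1)$, where $j$ is the step just before $\gamma$ reaches $B(z,\max(d(s_N),d_0))$.

Divide the time during which $d(s_j)\ge d_0$ into stages. In the disc coordinates of its initial state, a stage ends when $\gamma$ leaves $\{|\zeta|>1-\eta,\ |\arg\zeta|<\pi/2\}$. The second fact shows that $X$ changes by $O(1)$ during a stage.

If the stage ends at argument $\pm\pi/2$, then $\gamma$ has entered $B(\pm i,\eta)$. For a small fixed $\eta$ this has probability at most $1/2$, by Lemma 3.5(a). Otherwise the conformal radius has decreased by a fixed factor. So the number of stages before $d(s_j)<r$ is dominated by a sum of $C(1+\log(d/r))$ independent geometric variables. ∎

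**Lemma 4.2.** *$\Phi$ never vanishes. If $d(s)$ and $d(s')$ are within a factor $4$, then $|\Phi(s')/\Phi(s)-1|\le C\sigma$. Moreover $\arg\Phi=O(\sigma)$. Finally, if $\lambda$ is the value of $\Phi$ at a state with $d$ comparable to $d(s)$, then*
$$e^{-i\sigma X(s,s_N)}\Phi(s_N)=\lambda(1+\sigma\Xi),\qquad \mathbb E|\Xi|^2\le C. \tag{4.2}$$

*Proof.* Lattice rotations and translations preserve $\Phi$ and act transitively on mid-edges, so the targets may be taken equal. We prove the ratio bound with a constant $C_1$, by induction on $\max(d(s),d(s'))$. For bounded $d$ it follows from $|Y_s|\le Cd$.

For the inductive step let $d=\min(d(s),d(s'))$ and $N=B(z,d/10)$. Let $\lambda$ be the value of $\Phi$ at a state with domain $N$, and put $\xi=\Phi(s_N)/\lambda-1$. Fix $\beta>0$ much smaller than the exponent in Lemma 4.1. Applying the induction hypothesis along dyadic discs gives
$$|\xi|\le CC_1\sigma\,(d/d(s_N))^{\beta},$$
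provided $C_1\sigma$ is small. Lemma 4.1 and (4.1) then give $\|\xi\|_2\le CC_1\sigma$ and
$$\Phi(s)/\lambda=1+\mathbb E\xi+O(\sigma),$$
where the last constant does not depend on $C_1$. The same holds for $s'$.

Choose reference paths for $s$ and $s'$ that agree in $B(z,d/2)$. By Lemmas 3.2 and 3.3 we can couple so that $s_N=s'_N$ except with probability $C\sigma$. By Cauchy–Schwarz,
$$|\Phi(s)-\Phi(s')|\le(C\sigma+CC_1\sigma^{3/2})|\lambda|.$$
Also $|\Phi(s)|\ge|\lambda|/2$. Choosing $C_1$ large and then $\sigma_0$ small closes the induction. The same estimates give (4.2).

Reflection conjugates $\Phi$, so $\arg\Phi\in\pi\mathbb Z+O(\sigma)$. Comparing successive scales, starting from bounded $d$, shows that the multiple of $\pi$ is zero. ∎

### 4.2 Continuity in the interior

**Lemma 4.3.** *If $z,z'$ are mid-edges with $|z-z'|\le r$, $r\ge1$ and $\operatorname{dist}(z,\partial\Omega)\ge Kr$, then $F(z')/F(z)=1+\sigma\,o(1)$ as $K\to\infty$.*

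*Proof.* We treat the three factors in (4.1). By Koebe, $w_s(z')-w_s(z)=O(1/K)$.

There is a lattice rotation $\iota$ of order $m\in\{2,3,6\}$ with $\iota z=z'$, whose centre is within $r$ of $z$. For any rotation-invariant function $f$ of a state and a target, telescoping gives
$$\sum_{j=1}^m\big(f(\iota^js,z')-f(\iota^js,z)\big)=0. \tag{4.3}$$
So it suffices to show that the terms of this sum are nearly equal. For $f=\log Z$ they agree up to $\sigma\,o(1)$, by Lemmas 3.3(b) and 3.6 with $\rho_*$ joining $z$ to $z'$.

It remains to treat $\delta(s)=\Phi(s,z')-\Phi(s,z)$. Let $b(K)$ be the supremum of $|\delta(s)|/(\sigma|\Phi(s,z)|)$ over all data allowed in the lemma, including $\sigma$ and $V$. It is nonincreasing, and it is finite for $K\ge10$ by Lemma 4.2.

Take $N=B(z,d(s)/10)$. By Lemmas 3.3 and 3.6, the models with targets $z$ and $z'$ can be coupled to agree outside $B(z,\sqrt Kr)$ with probability $1-o(1)$. By Lemma 4.1, also $d(s_N)\ge2\sqrt Kr$ with probability $1-o(1)$. When both hold, the revealed parts coincide and the two values of $X$ differ by $O(K^{-1/2})$. On the remaining event, (4.2) shows that the difference of the two integrands contributes $\sigma|\lambda|o(1)$.

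Put $\tilde\delta=\delta(s_N)\mathbf 1\{d(s_N)\ge2\sqrt Kr\}$. Then $\|\tilde\delta\|_2\le C\sigma|\lambda|\,b(\sqrt K)$, and
$$\delta(s)=\mathbb E\tilde\delta+\sigma|\lambda|\big(o(1)+O(\sigma)\,b(\sqrt K)\big).$$
The same holds for $\iota^js$ with the same $N$. The laws of $s_N$ and $(\iota^js)_N$ differ by at most $C\sigma$ in total variation. Cauchy–Schwarz and (4.3) therefore give
$$b(K)\le o(1)+C\sqrt{\sigma_0}\;b(\sqrt K).$$
For small $\sigma_0$ this forces $b(K)\to0$. ∎

### 4.3 Locality near the boundary

**Lemma 4.4.** *Let $s,s'$ be states with the same target $z$, and let $d=d(s)$. Suppose that, for some reference paths, every chain from $z$ to a triangle where the domains or paths differ leaves $B(z,Kd)$. Then $\Phi(s')/\Phi(s)=1+\sigma\,o(1)$ as $K,d\to\infty$.*

*Proof.* Let $N$ be the component of $\Omega\cap B(z,\sqrt Kd)$ containing $z$. By Lemmas 3.3 and 3.6 we can couple the configurations to agree on $N$ with probability $1-o(1)$. Then $s_N=s'_N$, and the two values of $X$ differ by $Y_s-Y_{s'}$. By (4.2), it suffices to prove that $Y_s-Y_{s'}\to0$ in probability.

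Fix $\eta>0$ and let $D=g_s^{-1}\{|\zeta|\le1-\eta\}$. By Lemma 3.5(a), with probability $1-o(1)$ neither path leaves $N$ after hitting $D$. In that case the two paths coincide from their first visit to $D$.

By Beurling's estimate and the maximum principle, $\log|g_s/g_{s'}|\to0$ uniformly on $N$. Hence $\arg(g_s/g_{s'})$ has oscillation $o(1)$ on $D$. The common part of the paths therefore contributes $o(1)$ to $Y_s-Y_{s'}$.

Before hitting $D$, the curve $g_s(\gamma)$ can reach argument $\pm\sqrt\eta$ only by entering $B(e^{\pm i\sqrt\eta},\eta)$. This has probability at most $C\eta^c$, by Lemma 3.5(a). The same holds for the second path, with $2\eta$ in place of $\eta$. Now let $\eta\to0$. ∎

## 5 Convergence of the interface

In this section $(\sigma_k,V_k)$ are good, $|\Omega_k|\le V_k$ and $R_k=|\varphi_k'(0)|\to\infty$. We assume that $\sigma_k$ converges to some $\sigma\in[0,\sigma_0]$. The case $\sigma=0$ will be essential.

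### 5.1 The limit of the observable

Let $\psi_a:\Omega_k\to\mathbb H$ be a conformal map sending the source $a$ to $\infty$. For $\zeta\in\mathbb D$, let $z$ be the mid-edge nearest to $\varphi_k(\zeta)$, and put
$$u_k(\zeta)=\sigma_k^{-1}\big(\log|F(z)|+i\arg\Phi(s,z)\big)-\log|\psi_a'(z)|.$$
Since $w_s=-\arg\psi_a'+\text{const}$, the function $F$ is a constant multiple of $(\psi_a')^{\sigma_k}e^{\sigma_ku_k}$.

**Proposition 5.1.** *$u_k-\operatorname{Re}u_k(0)\to0$ locally uniformly.*

*Proof.* **Step 1: holomorphic limits.** Pass to a subsequence along which $(\varphi_k-\varphi_k(0))/R_k$ and the position of the source converge. By Lemmas 4.2 and 4.3, we may assume that $u_k-\operatorname{Re}u_k(0)$ converges to a continuous function $u$ with bounded imaginary part.

Let $z_0$ be the mid-edge nearest to $\varphi_k(0)$. The functions $(F/F(z_0)-1)/\sigma_k$ converge too. Their discrete contour integrals vanish, by Lemma 2.1. By Morera's theorem, $u$ is holomorphic.

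We will use the following remark. The limit of the rescaled maps has a finite radial limit at almost every $\zeta\in\partial\mathbb D$. For such $\zeta$, the distance from $\varphi_k(t\zeta)$ to $\partial\Omega_k$ is $o(R_k)$ as $k\to\infty$ and then $t\to1$. By (2.1), Lemma 4.4 then applies at $\varphi_k(t\zeta)$ to any change of domain or source that stays away from $\zeta$ in $\overline{\mathbb D}$.

**Step 2: domains with a flat piece.** Suppose $\partial\Omega_k$ contains a lattice segment of length $cR_k$, bounding a half-disc of $\Omega_k$ at bounded hyperbolic distance from $\varphi_k(0)$. Consider sources in the middle half $I$ of this segment.

Compare the state with its mirror image in the normal line at a point of the segment. Lemma 4.4 shows that $\operatorname{Im}u$ vanishes on the segment. So $u$ extends analytically across it. By the remark, the boundary values of $\operatorname{Im}u$ elsewhere do not depend on the source. Thus $u$ is the same for all sources in $I$.

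Let $b,b'\in I$ differ from the source. Let $z,z'$ lie above them at the same height $y\ll R_k$. Compare $\Omega_k$ with its translate by $b-b'$. Lemmas 3.3(b), 3.6 and 4.4 give
$$\frac{|F(z)|}{|F(z')|}=\frac{Z(a,b)}{Z(a,b')}\,(1+\sigma_ko(1)).$$
Let $k\to\infty$ and then $y/R_k\to0$. In the rescaled limit domain we obtain
$$\sigma_k^{-1}\log\frac{Z(a,b)}{Z(a,b')}\ \longrightarrow\ \log\frac{H(a,b)}{H(a,b')}+u(b)-u(b'). \tag{5.1}$$
Here $H$ is the boundary Poisson kernel. It is symmetric, and $H(a,b)\sim|a-b|^{-2}$ as $b\to a$.

Since $Z(a,a')=Z(a',a)$, for a small displacement $y$ along $I$ we have
$$\frac{Z(a,a+y)}{Z(a',a'+y)}=\frac{Z(a,a+y)}{Z(a,a')}\cdot\frac{Z(a',a)}{Z(a',a'+y)}.$$
Apply $\sigma_k^{-1}\log$, let $k\to\infty$, and then let $y/R_k\to0$. By (5.1) the right side tends to $2(u(a)-u(a'))$. The left side tends to $0$, by Lemmas 3.3(b) and 3.6 for $\Omega_k$ and its translate, with $\rho_1=\rho_2=\emptyset$. So $u$ is a real constant on $I$, and hence $u\equiv0$.

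**Step 3: general domains.** We may assume that the source is $\varphi_k(1)$. Remove from $\Omega_k$ a lattice hexagon of side $cR_k$ around $\varphi_k(0)$, together with the triangles meeting $\varphi_k([0,1))$. The main remaining component has a flat piece, and we place its source there.

Step 2 and the remark show that $\operatorname{Im}u$ has radial limit $0$ almost everywhere. Being bounded and harmonic, it vanishes. Hence $u\equiv0$. ∎

### 5.2 The driving function

We use the following result [KS, Theorem 1.5 and Corollary 1.7]. Call a crossing of a boundary annulus *unforced* if it lies in a component that does not separate the tip from the target. Suppose that, at every stopping time, an annulus of some fixed ratio has an unforced crossing with conditional probability less than $1/2$. Then the images of the curves in $\mathbb D$ are tight. Their limits are Loewner curves, and the driving functions converge jointly with the curves.

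**Proposition 5.2.** *$\varphi_k^{-1}(\gamma_k)$ converges to $\mathrm{SLE}_\kappa$ with $\kappa=6/(1+2\sigma)$, together with its driving function.*

*Proof.* For lattice curves it suffices to check the hypothesis at mid-edges and for inner radii at least one. In a component that does not separate the tip from $b$, all boundary sites have one colour. Giving this colour to its interior sites produces a reference configuration that avoids all such components, apart from a bounded margin. So Lemma 3.4(a) gives the hypothesis.

Map $\Omega_k$ to $\mathbb H$, sending $a,b$ to $0,\infty$. Let $g_t$ be the Loewner maps and $U_t$ the driving function. Stop the curve when it leaves a fixed half-disc, and let $z$ lie far outside this half-disc. Use a subscript $j$ for the domain left after $j$ steps, and let $W_j$ be the turning so far. Decomposing over the next step shows that
$$M_j(z)=e^{-i\sigma_kW_j}F_j(z)/Z_j(a_j,b)$$
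is a martingale. Put
$$Q_t(z)=\log\frac{z^2g_t'(z)}{(g_t(z)-U_t)^2}=\frac{2U_t}{z}+\frac{U_t^2-6t}{z^2}+O(z^{-3}).$$

By (2.1), removing whole triangles instead of the slit changes the conformal data by $o(1)$. Proposition 5.1 holds for every sequence of domains, so it applies uniformly in $j$. It gives
$$\sigma_k^{-1}\log\big(M_j(z)/M_0(z)\big)=Q_t(z)+c_j+o(1),$$
where $c_j$ does not depend on $z$.

To find $c_j$, take $z$ near $b$, and close to the boundary as in the remark of Step 1. Compare the original and the slit domain, using reference paths that agree beyond the tip. Lemmas 3.3(b) and 3.6 give
$$\frac{Z_j(a_j,z)}{Z_j(a_j,b)}=\frac{Z_0(a,z)}{Z_0(a,b)}(1+\sigma_ko(1)).$$
Lemma 4.4 gives the same precision for $\Phi$. The winding increment $X(z)$ tends to $0$ as $z\to b$, since all simple paths from $a$ to $b$ turn by the same amount. So $c_j=o(1)$.

The bounded martingales $(M_j/M_0-1)/\sigma_k$ now show that, in any limit, $(e^{\sigma Q_t(z)}-1)/\sigma$ is a martingale up to the stopping time. For $\sigma=0$ this expression means $Q_t(z)$. Its first two coefficients at infinity are $2U_t$ and $(1+2\sigma)U_t^2-6t$. By Lévy's theorem, $U$ is $\sqrt\kappa$ times a Brownian motion. ∎

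## 6 Removing the hypothesis

We use the following support property for $4<\kappa<8$ [MW, Lemmas 2.3 and 2.5]. With positive probability, $\mathrm{SLE}_\kappa$ follows a given simple path closely. If that path ends on the boundary, then with positive probability it also hits the boundary near that end.

**Proposition 6.1.** *For a suitable absolute constant $L$, there is $\sigma_1>0$ such that $(\sigma,V)$ is good for all $\sigma\le\sigma_1$ and all $V$.*

*Proof.* Let $P(\sigma,V)$ be the largest of the probabilities in the definition of goodness. For fixed $V$ it is a maximum of finitely many continuous functions of $\sigma$. By the Russo–Seymour–Welsh (RSW) estimate for percolation, $P(0,V)\le1/16$ for all $V$ once $L$ is large.

Suppose the proposition fails for such an $L$. By the intermediate value theorem, there are positive $\sigma_k\to0$ and $V_k$ with $P(\sigma_k,V_k)=1/8$. These pairs are good, so Sections 3–5 apply. Let $p_k(t)$ be the supremum of the probability that a loop crosses a tube of length $t$, over domains with no sources and at most $V_k$ triangles.

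**Step 1.** *There are absolute constants $t_0,c_0>0$ with $\limsup_k p_k(t_0)\le1-c_0$.*

Take a sequence of tubes of length $t_0$. Suppose first that their widths stay bounded. By Lemma 2.2, a crossing loop gives a black path across an annulus of bounded size and ratio $c\sqrt{t_0}$. The interior colours in a bounded region become uniform as $\sigma_k\to0$, because changing them alters the weight by a factor $1+o(1)$. By RSW the limiting probability is at most $1/2$, if $t_0$ is large.

Suppose instead that the widths tend to infinity. Add sources near $-t_0$ and $-t_0+i\pi$ in strip coordinates. By Lemma 2.2 and Proposition 5.2, the interface converges to $\mathrm{SLE}_6$. With an absolute probability $c_0>0$, this curve has a subarc within the tube joining the two sides, and never reaches the right end.

On the corresponding lattice event, a loop crossing the tube must pass through one of two gaps of conformal size $o(1)$. Given $\gamma$, this has probability $o(1)$, by Lemmas 2.2 and 3.5(b). So with probability at least $c_0-o(1)$ no arc crosses the tube. By Lemmas 3.2 and 3.3, removing the sources changes this probability by $O(\sigma_k)$.

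**Step 2.** *For large $k$, we have $p_k(t)\le C_0t^{-12}$ for all $t\ge1$, with $C_0$ absolute.*

A tube of length $2jt_0$ contains $j$ tubes of length $t_0$, separated by tubes of the same length. Apply Lemma 3.3(a) to two copies of one model, with $N$ and $\Delta$ at opposite ends of a separating tube. It shows that the $j$ crossing events are independent up to an error $O(j\sigma_k)$. Thus $\limsup_kp_k(2jt_0)\le(1-c_0)^j$.

This proves the claim on each bounded range of $t$. For $t\ge T(L)$, Lemma 3.5(b) gives $p_k(t)\le t^{-12}$.

**Step 3.** All constants in this step are absolute. Let $A(p,r,Lr)$ be a boundary annulus. In each component of $\Omega$, take a maximal $1$-separated set for the hyperbolic metric, and keep the points with $|y-p|\le CLr$. Give them the weights
$$e(y)=\Big(\frac{\operatorname{dist}(y,\partial\Omega)}{r+|y-p|}\Big)^2\le1.$$
The discs $B(y,c\operatorname{dist}(y,\partial\Omega))$ are disjoint, so $\sum_y e(y)\le C\log L$.

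Suppose a loop crosses the annulus. Join a point of the loop in the inner disc to a point outside the annulus by a hyperbolic geodesic. Choose net points $y_1,y_2,\dots$ near the integer times of a subarc crossing the annulus. Integrating the variation of $\log(r+|y-p|)$ gives
$$\sum_i\sqrt{e(y_i)}\ge c\log L.$$

Let $y_i$ have the largest weight. There must be $j$ with $m=|i-j|\ge c'\log L$ and $e(y_j)\ge m^{-4}$. Otherwise the sum would be at most $2c'\log L+C$.

Since hyperbolic triangles are thin, the loop crosses a tube of length $m-C$ determined by the pair $(y_i,y_j)$. By Step 2 this has probability at most
$$Cm^{-12}\le C(\log L)^{-4}e(y_i)e(y_j).$$
Summing over pairs gives $P(\sigma_k,V_k)\le C(\log L)^{-2}$. For a large absolute $L$ this is less than $1/8$, a contradiction. ∎

*Proof of Theorem 1.2.* For $\sigma>0$, combine Propositions 5.2 and 6.1. For $\sigma=0$, let $\sigma_k\to0$ so fast that the model in $\Omega_k$ is within $o(1)$ of percolation in total variation. ∎

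From now on $0\le\sigma\le\sigma_1$ and $\kappa>16/3$. The lemmas of Section 3 also hold at $\sigma=0$, where there are no marks. We will decrease $\sigma_1$ twice more.

## 7 Exploration trees and loops

### 7.1 Contacts on the lattice

Consider the model with two boundary sources. Say that $\gamma$ **touches** a boundary arc if it visits a triangle with a corner on that arc. A **gate** is the region between two disjoint crosscuts, each joining the black arc to the white arc, whose extremal distance exceeds a large absolute constant.

**Lemma 7.1.** *There is $p>0$ such that, for every gate and each of its two sides, $\gamma$ touches that side before it has crossed the gate with probability at least $p$.*

*Proof.* We use induction on $|\Omega|$. Map $\Omega$ to the strip, sending the sources to $\mp\infty$. By Ahlfors' distortion theorem the gate contains a long tube. Say we wish to touch its lower side. Let $\ell$ be the width of its middle third.

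Suppose $\ell\le\ell_0$. Take a short crosscut of the middle third, and give the upper colour to all interior corners of the triangles it meets. Then $\gamma$ can pass this crosscut only by touching the lower side. The recolouring has bounded cost, so the probability is at least some $p(\ell_0)>0$.

Suppose $\ell>\ell_0$. There is an absolute $c>0$ such that, for any $\eta>0$ and $\ell_0\ge\ell_0(\eta)$, the following has probability at least $c$: before reaching the right end, $\gamma$ comes within $\eta$ of the middle third of the lower side. This follows from Proposition 5.2. Stop at the first such time, and let $y$ be the nearest boundary point. We may assume that $\gamma$ has not yet touched the lower side.

Follow a semicircle about $y$, of radius between $2\eta$ and $1$, from its right end until it meets a visited triangle. It arrives on the upper side of $\gamma$, because $\gamma$ and the segment from its tip to $y$ together form a crosscut. These arcs therefore bound $M$ well-separated gates of the remaining domain, with $M\to\infty$ as $\eta\to0$. Their lower sides lie on the original lower side, and $\gamma$ must cross them all before leaving the tube on the right.

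By induction, $\gamma$ touches with probability at least $c(1-(1-p)^M)$. This is at least $p$ if $M\ge2/c$ and $p\le c/2$. Choose $M$, then $\eta$, then $\ell_0$, and finally $p=\min(c/2,p(\ell_0))$. ∎

Letting $M\to\infty$ in this argument shows more. When $\gamma$ comes very close to the boundary, with high probability it touches nearby, after adding only $o(1)$ capacity as seen from its target. We apply this in the slit domains at rational times, and obtain:

**(C)** *In a coupling where $\gamma_k$ converges to SLE, each contact of the SLE that closes a pocket is matched, with probability tending to one, by a lattice contact at a nearby time and place.*

### 7.2 Branches

We recall the **branch** from a boundary mid-edge to an interior site $z$ [S, Section 2.1]. On entering a triangle, it turns right if the opposite site is black and left if it is white. If that turn would cut it off from $z$, it turns the other way. It ends when the opposite site is $z$, and we extend it straight to $z$. Its total turning is $\frac\pi3h(z)$.

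An **exploration state** consists of the unexplored component containing $z$, the tip, and the boundary colours. Either the boundary is monochromatic, or the branch is following a loop whose remainder is a path between two boundary sources. A period of the second kind is an **excursion**.

Define $Y$ and $X$ for the branch as in Section 4.1. Let $\theta$ be $2\pi$ times the harmonic measure from $z$ of the black boundary, and call $\min(\theta,2\pi-\theta)$ the **gap**. Measure time by the decrease of the logarithm of the conformal radius. Up to $o(1)$, $X$ is the radial driving function.

Radial $\mathrm{SLE}_\kappa(\kappa-6)$ is given by
$$d\theta=\sqrt\kappa\,dB+\frac{\kappa-4}{2}\cot\frac\theta2\,dt,\qquad dX=d\theta-\cot\frac\theta2\,dt, \tag{7.1}$$
with $\theta$ reflecting instantaneously at $0$ and $2\pi$ [S, Section 4.3].

**Lemma 7.2.** *If $\sigma_1$ is small, there are $K,c>0$ with the following property. Fix a small $\eta$, and start from a monochromatic state with $d$ large. With probability at least $c$, the gap reaches $c\eta$ before the branch leaves $B(1,K\eta)$ in disc coordinates.*

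*Proof.* Say the boundary is white. Let $J$ be the arc of length $\eta$ clockwise from $1$, and fix $K$ large. Add sources at distance $K^2\eta$ on both sides of $1$. By Proposition 5.2 and (C), the interface touches $J$ with probability at least some $c_1>0$, uniformly for small $\sigma$.

By Lemmas 3.2 and 3.3, without sources there is probability at least $c_1/2$ that a loop touches $J$ and leaves $B(1,K\eta)$. On this event an excursion starting on $J$ leaves $B(1,K\eta)$. Indeed, the branch advances clockwise along the boundary, and its excursions cut off from $z$ all the loops touching the arc it has passed [S, Proposition 2.5].

By Lemma 3.5(b) there is $M$ such that, with probability at least $1-c_1/4$, fewer than $M$ loops join $B(1,\eta)$ to the outside of $B(1,K\eta/2)$. If both events occur, one of these excursions passes both $K\eta/2$ and the largest radius reached before it, and then advances by a further $K\eta/(2M)$.

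In the coordinates of the state at that passage, the advance has size at least $c(M)\eta$, by Koebe. If the gap is below $c\eta$, Lemma 3.5(a) bounds its conditional probability by $c_1/(8M)$, provided $c$ is small enough. So the gap reaches $c\eta$ with probability at least $c_1/8$. ∎

**Proposition 7.3.** *For any exploration states with $d\to\infty$ and $\theta\to\theta_0$, the pair $(X,\theta)$ converges in law, locally uniformly, to the solution of (7.1). In particular, part 1 of Theorem 1.1 holds.*

*Proof.* Consider first an excursion with a positive limiting gap. By Proposition 5.2 and the coordinate change of [SW], $(X,\theta)$ converges to (7.1) until the gap falls to any fixed $\varepsilon>0$.

Once the gap is at most $\varepsilon$, the rest of the loop stays within $\sqrt\varepsilon$ of the tip with probability $1-O(\varepsilon^c)$, by Lemma 3.5(a). So convergence holds up to the end of the excursion. Excursions whose initial gap tends to zero are negligible for the same reason.

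Now fix $\eta$ and couple the branch with (7.1) in rounds, much as in [S, Section 6]. Each round has three parts.

1. Run the branch from its monochromatic state until the gap reaches $c\eta$ or the branch leaves $B(1,K\eta)$. This changes $X$, $\theta$ and time by $O(\eta)$.
2. Run (7.1) from the same endpoint of $[0,2\pi]$ until it has the same gap. By optional stopping, $\int|\cot(\theta/2)|\,dt$ has mean $O(\eta)$ over this period. So do the changes in $X$ and in time.
3. Match the two excursions as above.

The scale function of $\theta$ near $0$ behaves like $\theta^{8/\kappa-1}$. By Lemma 7.2, the gap therefore reaches $\pi$ in each round with probability at least $c\eta^{8/\kappa-1}$. Since $8/\kappa-1<1/2$, any fixed time is exceeded within $\eta^{-1/2}$ rounds with high probability. The unmatched parts of these rounds contribute $O(\eta^{1/2})$ in mean. Let $d\to\infty$ and then $\eta\to0$. ∎

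### 7.3 Loops

We use the following description of nested $\mathrm{CLE}_\kappa$. It comes from [S, Sections 4–5], made unconditional by [MS]; see also [GMQ, Section 2].

The loops are continuous and locally finite, and neither they nor a branch pass through a given point other than the target of that branch. Each excursion of $\theta$ traces part of a loop. From a stopping time within the excursion, the rest of that loop is a chordal $\mathrm{SLE}_\kappa$ back to its starting point. Given the loops completed so far, the others form independent nested ensembles in the complementary components.

Let $T$ be the first time at which the continuum branch towards $\zeta_1$ separates two of the points $\zeta_i$. It is finite by local finiteness. We claim that $T$ lies within, or at the end of, an excursion.

Otherwise $\theta$ returns to an endpoint, say $0$, at times increasing to $T$. The pocket closed at time $T$ lies on one side of the tip. On the left, its boundary would contain a piece of the black side of the trace, but that side disappears whenever $\theta=0$. On the right, a boundary point of the pocket would collide with the force point at time $T$. But the Loewner flow increases the distance between two points on opposite sides of the tip. This proves the claim.

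*Proof of part 2 of Theorem 1.1.* We use induction on $m$, the case $m=1$ being empty. Take the coupling of Proposition 7.3 with target $\zeta_1$. For small $\eta$, the excursion containing $T$ is with high probability a matched one, and its matching starts before $T$.

At that moment the two unexplored domains are close in the Carathéodory sense, because the driving functions are close. We match the whole remainder of this loop, using Proposition 5.2. There are now three kinds of loops.

- An earlier loop surrounds all the punctures or none. It surrounds them exactly when its excursion crosses $[0,2\pi]$. The numbers of such loops agree in the two pictures.
- The class of the current loop is determined by that of its remainder, closed along the short boundary arc of the unexplored domain. The two remainders are uniformly close and stay away from the punctures. So the classes agree.
- Every other relevant loop lies in a complementary component of the loops found so far. By (C), the punctures are divided among these components in the same way in both pictures. The components are close in the Carathéodory sense, and each contains fewer than $m$ punctures.

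In both pictures the ensembles in different components are conditionally independent. The induction hypothesis applies to each of them. ∎

## 8 Height functions

The field in part 3 of Theorem 1.1 is $Y(z)=\frac\pi3h(z)-w(z)$. Put
$$\mu(\theta)=\frac{6-\kappa}{\kappa-4}(\theta-\pi),\qquad v=\frac{2\sqrt\kappa}{\kappa-4}.$$
By (7.1),
$$d\big(X+\mu(\theta)\big)=v\,dB. \tag{8.1}$$

We first record a moment bound. By Proposition 7.3, from any state with $d\ge d_0$ there is probability at least $c$ that time advances by $c$ before $|X|$ exceeds $1$. For $d\le d_0$ the remaining winding is bounded, as in Lemma 4.1. Counting stages gives, for every $q$,
$$\Big\|\sup_{t'\le t}|X_{t'}|\Big\|_q\le C_q(1+t). \tag{8.2}$$

The main point is to show that small scales add nothing to the mean of $Y$. This requires two branches to merge exactly.

Let $\mathcal E$ be the event that $\omega$ contains an arc $\alpha$ in $B(z,d/10)$, with a subarc $\alpha'$ away from its ends, such that the complement of the triangles of $\alpha$ has these properties:

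- the component $U$ of $z$ is bounded and contains $B(z,d/K)$;
- only triangles of $\alpha'$ share a side with $U$;
- no triangle of $\alpha'$ shares a side with the unbounded component.

**Lemma 8.1.** *If $\sigma_1$ is small, there are $K,c>0$, independent of $\sigma$, such that $\mathbb P(\mathcal E)\ge c$ for all exploration states with $d$ large. On $\mathcal E$, the branch enters $U$ at a mid-edge determined by the colouring of $B(z,d/10)$.*

*Proof.* Consider chordal $\mathrm{SLE}_6$ in a disc about $z$. By the support property, with positive probability it first draws a stem ending near $z$. Then, staying in $B(z,d/10)$, it closes a pocket around $B(z,d/K)$ without using the stem, and afterwards hits both sides of the stem. These last two contacts hide the arc around the pocket from the outside.

By Proposition 5.2 and (C), $\mathcal E$ therefore has probability bounded below in a lattice disc with two sources, uniformly for small $\sigma$ and large $d$. Lemmas 3.2 and 3.3 transfer the bound to any state, with error $O(\sigma)$.

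On $\mathcal E$ the branch must meet the loop containing $\alpha$, and it first does so outside $\alpha'$. It follows this loop, with black on its left, for as long as the rest of the loop borders $U$. So it enters $U$ from the last triangle of $\alpha'$ that borders $U$. ∎

**Lemma 8.2.** *The function $e(s)=\mathbb E[Y_s]-\mu(\theta(s))$ is bounded on exploration states, and tends to $0$ as $d(s)\to\infty$.*

*Proof.* Let $s'$ be the state when the conformal radius first falls below $d/(2K)$. Proposition 7.3, (8.1) and (8.2) give
$$e(s)=\mathbb E[e(s')]+o(1).$$
Let $\bar s$ be the mirror image of $s$ in a lattice line through $z$, with the colours exchanged. This operation preserves the rule defining the branch, so $e(\bar s)=-e(s)$.

Choose reference configurations for $s$ and $\bar s$ that are empty in $B(z,d/2)$ and give $z$ the same colour, adding a circuit if necessary. Apply Lemma 3.3 with $N=B(z,d/10)$. The involution also exchanges the colours on $N$, unless a marked loop surrounds $N$. Such a loop meets $B(z,d)$, so this has probability $O(\sigma)$ by Lemma 3.1.

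By Lemma 8.1 we can therefore couple so that $s'=\bar s'$ with probability at least $c/2$. Hence
$$|e(s)|=\tfrac12|e(s)-e(\bar s)|\le(1-c/2)\sup|e(s')|+o(1),$$
where the supremum is over states with conformal radius about $d/(2K)$. Since $|Y_s|\le Cd(s)$, this inequality shows first that $e$ is bounded, and then that $\limsup_{d\to\infty}|e|=0$. ∎

*Proof of part 3 of Theorem 1.1.* We claim the following for arbitrary exploration states and sites $z_1,\dots,z_m$ whose images converge to distinct points $\zeta_i\in\mathbb D$:
$$\mathbb E\prod_iY(z_i)\ \longrightarrow\ \sum_{\Pi}\ \prod_{\{i,j\}\in\Pi}v^2G(\zeta_i,\zeta_j)\prod_{i\text{ unpaired}}\mu(\theta(\zeta_i)). \tag{8.3}$$
Here $\Pi$ runs over partial pairings of $\{1,\dots,m\}$. The case $m=1$ is Lemma 8.2.

*A moment bound.* Let $r_i=\max(1,\min_{j\ne i}|z_i-z_j|)$. Stop the branch to $z_i$ when it has separated $z_i$ from all the other points, or when it ends. At each scale below $r_i$, Lemma 8.1 gives a fixed chance of separation. So the stopping time exceeds $\log(R_k/r_i)$ by a variable with an exponential tail.

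After these times, the remaining windings are conditionally independent and have bounded means. By (8.2) and Hölder's inequality, for points in a compact set,
$$\Big|\mathbb E\prod_iY(z_i)\Big|\le C\prod_i\big(1+\log_+(R_k/r_i)\big). \tag{8.4}$$
The same argument bounds all moments of the increments $X(z_i)$ up to the first separation.

*The continuum martingale.* Run the continuum branch towards $\zeta_1$ up to the time $T$ of Section 7.3. By target invariance [SW] and (8.1), each $M_t(\zeta_i)=X_t(\zeta_i)+\mu(\theta_t(\zeta_i))$ satisfies
$$dM_t(\zeta_i)=vP_t(\zeta_i)\,dB_t.$$
Here $P_t$ is the Poisson kernel at the tip, normalized to equal $1$ at $\zeta_1$. Hadamard's formula gives
$$dG_t(\zeta_i,\zeta_j)=-P_t(\zeta_i)P_t(\zeta_j)\,dt.$$
By Itô's formula, the right side of (8.3), with $G_t$ and $M_t$ in place of $G$ and $\mu(\theta)$, is a local martingale $N_t$. We have $G_t\le G$, and the moment bounds above pass to the limit. So $\mathbb EN_T=N_0$.

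*Induction on $m$.* Use the coupling of Section 7.3. By (C), the first lattice separation matches the separation at time $T$. It splits the points into the same two groups. The states seen from the $z_i$ and the increments $X(z_i)$ converge, as at the end of an excursion in Proposition 7.3.

The two groups are conditionally independent. By the induction hypothesis, the conditional expectation of $\prod_iY(z_i)$ converges in law to $N_T$. The moment bounds give uniform integrability, and (8.3) follows.

Finally, the bound (8.4) is locally integrable. By dominated convergence, all moments of $Y$ tested against a continuous function of compact support converge to those of $\mu(0)+v\Gamma$. A Gaussian law is determined by its moments, and $\mu(0)=-\pi(6-\kappa)/(\kappa-4)$. ∎

## 9 Open problems

**Problem 9.1.** Extend Theorem 1.1 to the whole curve (1.1) with $n<2$. The curve continues, for $1/4\le\sigma\le5/8$, as Nienhuis' critical line. Lemma 2.1 holds there too, but both our mixing estimates and the contraction in Lemma 4.3 use the smallness of $\sigma$.

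**Problem 9.2.** Treat small negative $\sigma$, where $n<1$ and $\kappa>6$. The weights (3.1) are then signed, so Lemma 3.3 needs a substitute.

**Problem 9.3.** Strengthen part 2 of Theorem 1.1 to uniform convergence of all macroscopic loops.

## References

[ADHLM] E. Averous, H. Duminil-Copin, T. He, P. Lammers, I. Manolescu. Conformal invariance of the planar four-state Potts model and its random-cluster representation. arXiv:2610.08507.

[BC] M. Basok, D. Chelkak. Tau-functions à la Dubédat and probabilities of cylindrical events for double-dimers and CLE(4). *J. Eur. Math. Soc.* 23 (2021).

[BH] S. Benoist, C. Hongler. The scaling limit of critical Ising interfaces is $\mathrm{CLE}_3$. *Ann. Probab.* 47 (2019).

[BLR] N. Berestycki, B. Laslier, G. Ray. Dimers and imaginary geometry. *Ann. Probab.* 48 (2020).

[CDHKS] D. Chelkak, H. Duminil-Copin, C. Hongler, A. Kemppainen, S. Smirnov. Convergence of Ising interfaces to Schramm's SLE curves. *C. R. Math.* 352 (2014).

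[CGHP] N. Crawford, A. Glazman, M. Harel, R. Peled. Macroscopic loops in the loop $O(n)$ model via the XOR trick. *Ann. Probab.* 53 (2025).

[CN] F. Camia, C. Newman. Two-dimensional critical percolation: the full scaling limit. *Comm. Math. Phys.* 268 (2006).

[DGPS] H. Duminil-Copin, A. Glazman, R. Peled, Y. Spinka. Macroscopic loops in the loop $O(n)$ model at Nienhuis' critical point. *J. Eur. Math. Soc.* 23 (2021).

[DS] H. Duminil-Copin, S. Smirnov. The connective constant of the honeycomb lattice equals $\sqrt{2+\sqrt2}$. *Ann. of Math.* 175 (2012).

[G] J.-B. Gouéré. Subcritical regimes in the Poisson Boolean model of continuum percolation. *Ann. Probab.* 36 (2008).

[GHZ] A. Glazman, M. Harel, N. Zelesko. Planar percolation and the loop $O(n)$ model. arXiv:2508.20917.

[GMQ] E. Gwynne, J. Miller, W. Qian. Conformal invariance of $\mathrm{CLE}_\kappa$ on the Riemann sphere for $\kappa\in(4,8)$. arXiv:1811.00514.

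[K] R. Kenyon. Dominos and the Gaussian free field. *Ann. Probab.* 29 (2001).

[KN] W. Kager, B. Nienhuis. A guide to stochastic Löwner evolution and its applications. *J. Stat. Phys.* 115 (2004).

[KS] A. Kemppainen, S. Smirnov. Random curves, scaling limits and Loewner evolutions. *Ann. Probab.* 45 (2017).

[MS] J. Miller, S. Sheffield. Imaginary geometry I, III, IV. *Probab. Theory Related Fields* 164 (2016); *Ann. of Math.* 184 (2016); *Probab. Theory Related Fields* 169 (2017).

[MW] J. Miller, H. Wu. Intersections of SLE paths: the double and cut point dimension of SLE. *Probab. Theory Related Fields* 167 (2017).

[N] B. Nienhuis. Exact critical point and critical exponents of $O(n)$ models in two dimensions. *Phys. Rev. Lett.* 49 (1982).

[O1] OpenAI. Square-lattice FK interfaces and nested loops for $1\le q<4$. Preprint, github.com/openai/math (2026).

[O2] OpenAI. Gaussian free-field limits of weighted integer Lipschitz heights. Preprint, github.com/openai/math (2026).

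[S] S. Sheffield. Exploration trees and conformal loop ensembles. *Duke Math. J.* 147 (2009).

[Sm1] S. Smirnov. Critical percolation in the plane: conformal invariance, Cardy's formula, scaling limits. *C. R. Acad. Sci. Paris* 333 (2001).

[Sm2] S. Smirnov. Discrete complex analysis and probability. *Proceedings of the ICM* (2010).

[SW] O. Schramm, D. Wilson. SLE coordinate changes. *New York J. Math.* 11 (2005).

[vdB] J. van den Berg. A uniqueness condition for Gibbs measures, with application to the 2-dimensional Ising antiferromagnet. *Comm. Math. Phys.* 152 (1993).
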